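\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\mm{\mathfrak m}
\newcommand\nn{\mathfrak n}
\newcommand\rr{\mathfrak r}
\newcommand\Acal{\mathcal A}
\newcommand\Ecal{\mathcal E}
\newcommand\Jcal{\mathcal J}
\newcommand\Lcal{\mathcal L}
\newcommand\Scal{\mathcal S}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}

\begin{document}

\title{Wave sources, shift estimates, and $L^1$ stability\\ for hyperbolic systems with $C^{1,1}$ flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

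\begin{abstract}
We prove that entropy solutions with small total variation to a strictly hyperbolic system of conservation laws exist, are unique, and are Lipschitz stable in $L^1$, as soon as the Jacobian of the flux is Lipschitz continuous. Nothing is assumed on the characteristic fields, and the estimate extends to front tracking approximations. This removes the hypothesis on averaged eigenvectors from a theorem of LeFloch, and lowers to $C^{1,1}$ the smoothness of the flux required by the theory of Bianchini and Bressan. The proof uses no viscosity. We treat the creation of waves as a prescribed source, and show that the right source is the fixed point of a contraction in a transport norm. Examples show that no weaker modulus of continuity of the Jacobian suffices, and that for three equations the smallness of the total variation cannot be dropped, however small the amplitude.
\end{abstract}

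\section{Introduction}

This paper determines how regular the flux of a strictly hyperbolic system must be for entropy solutions with small total variation to be Lipschitz stable in $L^1$. A Lipschitz continuous Jacobian is enough, whatever the characteristic fields, and no weaker modulus of continuity is. The main obstacle to a proof by front tracking is that approximate solutions do not depend continuously on their data. We get around it by separating the transport of waves from their creation.

We consider the system
\be\label{system}
\del_t u+\del_x f(u)=0,\qquad u=u(t,x)\in\R^N,\quad t\ge0,\ x\in\R,
\ee
near a state at which $Df$ has $N$ distinct real eigenvalues. Shocks are selected by Liu's condition \cite{Liu}. We seek the continuous dependence property
\be\label{goal}
\|u'(t)-u(t)\|_{L^1(\R)}\le L\,\|u'(0)-u(0)\|_{L^1(\R)},\qquad t\ge0,
\ee
for entropy solutions $u,u'$, and its analogue for front tracking approximations.

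For genuinely nonlinear or linearly degenerate fields, solutions were constructed by Glimm \cite{Glimm}. Property \eqref{goal} was obtained with shift differentials by Bressan, Colombo, Crasta, and Piccoli \cite{BC,BCP}, and then with weighted $L^1$ functionals \cite{BLY,LY,HL}. Ancona and Marson \cite{AM04} treated a wider class of $2\times2$ systems. Our starting point is LeFloch's Theorem~6.1 in \cite{LF}. It gives \eqref{goal} for limits of front tracking approximations with a smooth flux that need not be genuinely nonlinear, provided the eigenvectors and eigenvalues of an averaged matrix satisfy
\be\label{lefloch}
|\overline r_i(u_+,u')-\overline r_i(u_-,u')|\lesssim|\overline\lambda_i(u_+,u')-\overline\lambda_i(u_-,u')|.
\ee

The most general result we know of comes from the vanishing viscosity method. Bianchini and Bressan \cite{BB} constructed a Lipschitz semigroup for every strictly hyperbolic system with smooth flux; their estimates involve at least three derivatives of $f$. Front tracking approximations converge to this semigroup \cite{AM07}. Bressan and De Lellis \cite{BDL} showed that it contains all Liu-admissible solutions with values in its domain. They state this for $f\in C^2$, taking the semigroup from \cite{BB}. Interaction functionals for general smooth fluxes are developed in \cite{Bi,IL} and, recently, \cite{BM}.

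Our main result, Theorem~\ref{main}, gives existence, uniqueness, and \eqref{goal} for every strictly hyperbolic system with $f\in C^{1,1}$, together with the estimate for front tracking approximations. Condition \eqref{lefloch} is not needed. The constant $L$ depends only on $Df$ at the base state, and the allowed total variation is inversely proportional to the Lipschitz constant of $Df$. To our knowledge the theorem is new at this regularity, and even for smooth fluxes the proof is the first one for general systems that uses no parabolic or other dissipative approximation. It does not rely on the stability theorems just quoted.

The paper proceeds as follows.
\begin{enumerate}
\item In Sections~\ref{s2} and \ref{s3} we construct wave curves and estimate interactions for a $C^{1,1}$ flux. We use the convex envelope construction of \cite{BB}, with an explicit family of curves in place of the center manifold. As in \cite{Bi}, the amount of interaction is an area.
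\item In Section~\ref{section4} we introduce a front tracking scheme in which interactions create no waves. Waves are created only by prescribed sources. Strengths are multiples of a fixed number, as in \cite{Da}, and states are recomputed from left to right, in the spirit of \cite{Ri}. The scheme has finitely many fronts and depends continuously on its sources.
\item In Section~\ref{s5} we show that the residual of the scheme is, in a transport norm, the source plus a contraction of the source. This is the central step. It uses shift differentials \cite{BC} and a variant of the area functional of \cite{BB02}.
\item In Section~\ref{s6} we deduce the main theorem. The last step, uniqueness among all admissible solutions, adapts \cite{BDL,BG}.
\item In Section~\ref{s7} we show that neither the Lipschitz continuity of $Df$ nor, for $N=3$, the smallness of the total variation can be relaxed.
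\end{enumerate}

\section{Wave curves and the entropy condition}\label{s2}

\subsection{Waves, fronts, and fans}

We use the $\ell^1$ norm on $\R^N$. After an affine change of unknown and a scaling $f\mapsto f(\rho\,\cdot)/\rho$, we may assume that
\be\label{hyp}
\begin{gathered}
A:=Df\ \text{ is $1$-Lipschitz on the unit ball},\\
A(0)=\operatorname{diag}(\lambda_1,\dots,\lambda_N),\qquad\lambda_1<\dots<\lambda_N.
\end{gathered}
\ee
All constants $C,c>0$ depend only on $\lambda_1,\dots,\lambda_N$. All states and strengths are $O(\delta)$, where $\delta$ is sufficiently small. Fix disjoint compact intervals $\Scal_i$ centered at $\lambda_i$, and $\Lambda$ such that $\Scal_i\subset(-\Lambda,\Lambda)$.

Let $(e_i)$ be the canonical basis. For $s\in\Scal_i$ define a vector $r_i(u,s)$ and a scalar $\mu_i(u,s)$ by
\be\label{eigen}
(A(u)-s)\,r_i=(\mu_i-s)\,e_i,\qquad r_i\cdot e_i=1.
\ee
The rows $j\ne i$ form an invertible linear system for $r_i$, and row $i$ then gives $\mu_i$. The functions $r_i-e_i$, $\mu_i-\lambda_i$, and their first two $s$-derivatives are Lipschitz in $u$ and vanish at $u=0$.

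\begin{definition}\label{wave}
Let $\kappa\ge0$ and $\sigma\in\R$, with $\sigma\in\kappa\Z$ if $\kappa>0$. The {\rm nodes} are the points $p\in[0,1]$ with $\sigma p\in\kappa\Z$, or all points if $\kappa=0$. An {\rm $i$-wave} of strength $\sigma$ and mesh $\kappa$ is a pair $(u,s):[0,1]\to\R^N\times\Scal_i$ such that:
\begin{enumerate}
\item $du/dp=\sigma\,r_i(u,s)$;
\item the speed $s$ is nondecreasing, and constant between consecutive nodes;
\item $d(p):=\int_0^p(\mu_i(u,s)-s)$ is nonnegative at the nodes, and vanishes at $p=1$ and on the support of $ds$.
\end{enumerate}
Its left and right states are $u(0)$ and $u(1)$. A {\rm front} is a wave with constant speed and nonzero strength.
\end{definition}

By \eqref{eigen},
\be\label{RH}
f(u(p))-f(u(0))-\int_0^ps\,du=\sigma\,d(p)\,e_i.
\ee
Hence fronts satisfy the Rankine--Hugoniot relation. For $\kappa>0$, a wave is a finite succession of fronts with strictly increasing speeds.

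The definition has two symmetries. Replacing $u$ by $-u$ changes the sign of the strengths. Replacing $(x,f)$ by $(-x,-f)$ exchanges left and right and changes the sign of strengths and speeds.

\begin{lemma}[Existence and stability of waves]\label{exist}
Given $i,\kappa,\sigma$, there is a unique wave with prescribed left state, and a unique one with prescribed right state. It satisfies $|s-\lambda_i|\le C\delta$ and $u(1)-u(0)=\sigma\overline r$, where $\overline r:=\int_0^1r_i(u,s)\,dp=e_i+O(\delta)$. Two $i$-waves with the same nodes satisfy
\be\label{lip}
\|s-s'\|_{L^1(0,1)}+|\overline r-\overline r'|\le C\big(|u(0)-u'(0)|+|\sigma-\sigma'|\big).
\ee
If $\kappa\to0$ and the strengths and left states converge, then the waves converge to the corresponding wave of mesh $0$: uniformly for $u$, and in $L^1$ for $s$ when the limiting strength is nonzero.
\end{lemma}

\begin{proof}
Let $\Pi g$ be the derivative of the convex envelope of $\int_0^pg$. The operator $\Pi$ preserves order and integrals, so it is nonexpansive in $L^1(0,1)$ \cite{CT}. So is the operator $M$ that averages between consecutive nodes, with $M$ the identity if $\kappa=0$. Conditions 2 and 3 say exactly that $s=\Pi M\mu_i(u,s)$.

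For a measurable $s$ with values in $\Scal_i$, solve the equation in condition 1 from the given state. Since $\del_sr_i$ and $\del_s\mu_i$ are $O(\delta)$, the map $s\mapsto\Pi M\mu_i(u,s)$ is a contraction in $L^1$ with constant $C\delta$. It is Lipschitz with respect to the given state and to $\sigma$. This proves existence, uniqueness, and \eqref{lip}. The last assertion follows because $Mg\to g$ in $L^1$ when the spacing of the nodes tends to zero.
\end{proof}

The {\sl fan} with left state $u_-$ and strength $m\in\R^N$ is the succession of the waves of families $1,\dots,N$ with strengths $m_1,\dots,m_N$. For $\kappa=0$ its right state is $u_-+m$ plus a $C\delta$-Lipschitz function of $m$, by \eqref{lip}. Thus any two small states $u_\pm$ are joined by a unique fan of mesh $0$. We define the {\sl Riemann solution} $R=R(x/t)$ by $R(-\infty)=u_-$ and by letting $DR$ be the image of $du$ under the speed $s$ of this fan.

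\subsection{Liu's condition}

Fix $u_-$ and $\lambda\in\Scal_i$. Let $\gamma_\lambda(\tau)$ solve $d\gamma/d\tau=r_i(\gamma,\lambda)$ with $\gamma(0)=u_-$. This curve consists of all the small states $u$ for which $f(u)-f(u_-)-\lambda(u-u_-)$ is parallel to $e_i$, since that condition determines $u$ from its $i$-th component. The function
$$
g(\tau,\lambda):=\int_0^1\mu_i(\gamma_\lambda(p\tau),\lambda)\,dp-\lambda
$$
is strictly decreasing in $\lambda$ and has one zero $\overline\lambda(\tau)$. By \eqref{RH}, $\tau\mapsto\gamma_{\overline\lambda(\tau)}(\tau)$ is the $i$-th Hugoniot curve, and $\overline\lambda$ is the shock speed along it. The shock with parameter $\sigma$ satisfies {\sl Liu's condition} if $\overline\lambda(\tau)\ge\overline\lambda(\sigma)$ for all $\tau$ between $0$ and $\sigma$.

\begin{lemma}[Admissible shocks]\label{liu}
A shock satisfies Liu's condition if and only if it is a front of mesh $0$, that is, if and only if the Riemann solution joining its states is this single jump.
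\end{lemma}

\begin{proof}
Along $\gamma_\lambda$ with $\lambda=\overline\lambda(\sigma)$ we have $d(p)=p\,g(\sigma p,\lambda)$. This is nonnegative exactly when $\overline\lambda(\sigma p)\ge\lambda$. The second formulation follows from the uniqueness of the fan.
\end{proof}

\section{Wave interactions and cancellations}\label{s3}

From now on waves have mesh $\kappa>0$, and no constant depends on $\kappa$.

\subsection{Comparison of two arcs}

It is convenient to use the $i$-th component $\tau$ of $u$ as a parameter, and to denote $d/d\tau$ by a dot. An {\sl arc} over $J=[0,\ell]$ is a pair $(u,s)$ in which $s$ is a step function with values in $\Scal_i$ and total variation $O(\delta)$, and $\dot u=r_i(u,s)$. We put
$$
D(\tau):=-\int_\tau^\ell(\mu_i(u,s)-s).
$$
A wave of positive strength is an arc with $D\ge0$ at the nodes. A front of negative strength, read backward, is an arc with $D=0$ at both ends.

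\begin{lemma}\label{compare}
Let two arcs $(u^1,s^1)$ and $(u^2,s^2)$ over $J$ satisfy $u^1(\ell)=u^2(\ell)$. Set
$$
E(\tau):=-\int_\tau^\ell(s^2-s^1),\qquad I:=\int_{(0,\ell)}|E|\,\big(d\tau+|ds^1|+|ds^2|\big).
$$
Then $|u^2-u^1|\le C(|E|+I)$, and $D^1-D^2=\varrho E+O(I)$ with $1/2\le\varrho\le2$.
\end{lemma}

\begin{proof}
We have $\dot u^2-\dot u^1=O(|u^2-u^1|)+w\dot E$, where $w:=\int_0^1\del_sr_i(u^1,s^1+\theta\dot E)\,d\theta$. Since $|dw|\le C(d\tau+|ds^1|+|ds^2|)$, integration by parts gives
$$
|u^2-u^1|(\tau)\le C|E(\tau)|+CI+C\int_J|u^2-u^1|.
$$
As $\ell$ is small, it follows that $\int_J|u^2-u^1|\le CI$, and the first estimate holds. Similarly, $\dot D^1-\dot D^2=O(|u^2-u^1|)+\varrho\dot E$ with $\varrho:=1-\int_0^1\del_s\mu_i(u^1,s^1+\theta\dot E)\,d\theta$. We integrate by parts in the same way.
\end{proof}

\subsection{Interaction of two fronts}

To a collection of fronts of one family we associate its {\sl speed distribution} $\nu:=\sum|\sigma_\alpha|\,\delta_{s_\alpha}$, and we set
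$$
\Acal(\nu):=\iint|s-s'|\,d\nu(s)\,d\nu(s').
$$
Below, $q$ is a polynomial of degree at most two, and $\|q\|$ is the largest modulus of its coefficients.

\begin{proposition}[Interaction estimates]\label{inter}
Consider an $i$-front with strength $\sigma$ and speed $s$, followed on its right by a $j$-front with strength $\sigma'$ and speed $s'$. If $i=j$ and $\sigma\sigma'<0$, then $s\ge s'$.

Suppose that $s\ge s'$. Replace the two fronts by the fan with the same left state and with strength $\sigma e_i+\sigma'e_j$. There is a number $I\ge0$ with the following properties.
\begin{enumerate}
\item The right state changes by at most $CI$.
\item In each family, the old and new speed distributions $\nu,\widetilde\nu$ satisfy
\be\label{test}
\int|q|\,d\widetilde\nu\le\int|q|\,d\nu+C\|q\|\,I\qquad\text{for all }q.
\ee
\item If $i\neq j$, then $I=|\sigma\sigma'|$ and $\Acal(\widetilde\nu)\le C\delta I$ in each family. If $i=j$, then
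\be\label{gain}
\Acal(\nu)-\Acal(\widetilde\nu)\ge cI.
\ee
\item If $s>s'$, then $I>0$. If $s=s'$, then $I=0$, and the fan is empty or is a single front with speed $s$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $i\ne j$ and $s\ge s'$, then $i>j$. The left state of each wave moves by a bounded multiple of the strength of the other, and all assertions follow from \eqref{lip}. Let $i=j$.

\smallskip
1. Two $i$-fronts with a common end state $u_*$ satisfy
\be\label{adjacent}
|s-s'|\le C(|\sigma|+|\sigma'|).
\ee
Indeed, $s=\mu_i(u_*,s)+O(|\sigma|)$, the same holds for $s'$, and $\del_s\mu_i=O(\delta)$.

It suffices to find a wave of strength $\sigma'':=\sigma+\sigma'$ whose end states are within $CI$ of the two outer states, and which has the other stated properties. Moving its left state into place then changes $\int|q|\,d\widetilde\nu$ by $O(\delta\|q\|I)$ and $\Acal(\widetilde\nu)$ by $O(\delta^2I)$, by \eqref{lip}. By the two symmetries we may therefore assume $\sigma\ge|\sigma'|$. We take as the {\sl new wave} the one with the prescribed right state, and define two arcs.
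\begin{itemize}
\item If $\sigma'>0$, let $J=[0,\sigma'']$. Arc 1 is the new wave. Arc 2 consists of the two given fronts.
\item If $\sigma'<0$, let $J=[0,\sigma]$. Arc 1 is the left front. Arc 2 is the new wave on $[0,\sigma'']$, followed on $[\sigma'',\sigma]$ by the right front read backward.
\end{itemize}
In both cases the arcs agree at the right end of $J$. Let $E$ and $I$ be as in Lemma~\ref{compare}. At $\tau=0$ we have $D^1=D^2=0$. Hence $E(0)=O(I)$ and $u^2(0)-u^1(0)=O(I)$, which gives property 1.

\smallskip
2. We claim that
\be\label{area}
E\ge-CI,\qquad\int_JE\le I\le C\int_JE,\qquad\int_J\dot E^2\le CI.
\ee
At the ends of each front of arc 2 we have $D^2=0\le D^1$, so that $E\ge-CI$ there. Along such a front $E$ is concave, because $s^1$ is nondecreasing. Hence $\widetilde E:=E+CI\ge0$ on $J$.

The speed $s^1$ can jump only if $\sigma'>0$. At such a jump $D^1=0\le D^2$, so that
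\be\label{kinks}
|E|\le CI\qquad\text{at the jumps of }s^1.
\ee
Thus $\int|E|\,|ds^1|\le C\delta I$. At a jump of $s^2$ between fronts of lengths $l,l'$, estimate \eqref{adjacent} and concavity give
$$
\widetilde E\,|[s^2]|\le C(l+l')\,\widetilde E\le C\int\widetilde E\,d\tau,
$$
where the integral is taken over these two fronts. Summing, we find $I\le C\int_JE+C\delta I$, which gives the second assertion. Finally, $\int\dot E^2=-E(0)\dot E(0+)-\int E\,d\dot E\le CI$.

Put $k:=s-s'$, and suppose that $\sigma'<0$ and $k<0$. Then $E<0$ on $[\sigma'',\sigma)$, while $E$ is convex on $[0,\sigma'']$. So $E\le CI$ on $J$, and \eqref{area} forces $I=0$, a contradiction. This proves the first statement of the proposition. From now on $k\ge0$, and $\Acal(\nu)=2\sigma|\sigma'|k$.

\smallskip
3. Let $\sigma'>0$, and set $\overline s:=(\sigma s+\sigma's')/\sigma''$. Let $E_0\ge0$ be the primitive of $s^2-\overline s$ that vanishes at both ends of $J$. Then $\int E_0=\sigma\sigma'k/2$. The function $E_0-E$ is convex and piecewise affine, with derivative $s^1-\overline s$. It is $O(I)$ at the ends of $J$, and at least $-CI$ at its corners by \eqref{kinks}. Therefore
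$$
|E_0-E|\le CI,\qquad\int_J|s^1-\overline s|\le CI.
$$
By \eqref{area}, $I$ is comparable to $\sigma\sigma'k$. Also $\Acal(\widetilde\nu)\le C\delta I$, and \eqref{gain} follows. By Taylor's formula,
$$
\int|q|\,d\widetilde\nu\le\sigma''|q(\overline s)|+C\|q\|I\le\sigma|q(s)|+\sigma'|q(s')|+C\|q\|\Big(\frac{\sigma\sigma'}{\sigma''}k^2+I\Big).
$$
Since $k\le C\sigma''$ by \eqref{adjacent}, we obtain \eqref{test}.

\smallskip
4. Let $\sigma'<0$, and set $h:=E(\sigma'')=|\sigma'|k$. On $[0,\sigma'']$ the new speed is the nondecreasing function $s+\dot E$. Hence
$$
\Acal(\widetilde\nu)=2\int_0^{\sigma''}(2\tau-\sigma'')\dot E\,d\tau=2\sigma''(h+E(0))-4\int_0^{\sigma''}E.
$$
Since $\Acal(\nu)=2\sigma h$ and $\int_{\sigma''}^\sigma E=|\sigma'|h/2$, we get $\Acal(\nu)-\Acal(\widetilde\nu)=4\int_JE+O(\delta I)$. This is \eqref{gain}.

By convexity and \eqref{area}, $\int_0^{\sigma''}|\dot E|\le h+CI$. Write $q_s$ for the derivative of $q$. Taylor's formula gives
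$$
\begin{aligned}
\int|q|\,d\widetilde\nu&\le\sigma''|q(s)|+|q_s(s)|\,h+C\|q\|I,\\
|q_s(s)|\,h&\le|\sigma'|\big(|q(s)|+|q(s')|+C\|q\|k^2\big).
\end{aligned}
$$
As $|\sigma'|k^2\le\int_J\dot E^2\le CI$, we obtain \eqref{test}.

\smallskip
5. If $k>0$, then $E\not\equiv0$, so $I>0$. If $k=0$, then $\Acal(\nu)=0$, and \eqref{gain} gives $I=0$, that is, $E\equiv0$.
\end{proof}

\begin{corollary}\label{unique}
A succession of fronts with strictly increasing speeds is the fan determined by its left state and its total strength.
\end{corollary}

\begin{proof}
The families appear in increasing order. By Proposition~\ref{inter}, the strengths within one family have the same sign. The fronts of that family therefore form a wave, and this wave is unique by Lemma~\ref{exist}.
\end{proof}

\section{A functional for front tracking with sources}\label{section4}

\subsection{The scheme}

A {\sl source} is a point $(t_j,x_j)$ with $t_j\ge0$, together with a vector $m_j\in\kappa\Z^N$. An {\sl anchor} is a right-continuous step function $b:[0,\infty)\to\R^N$. Suppose we are given finitely many sources and an anchor, with {\sl size}
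$$
\sum_j|m_j|+|b(0)|+TV(b)\le\delta.
$$
We construct a piecewise constant function $U$, called a {\sl $\kappa$-solution}, starting from $U=b(0)$ for $t<0$.

An {\sl event} is a time at which fronts meet, a source is located, or $b$ jumps. Between events, each front moves with its own speed. At an event time $t$, every point $(t,x)$ carrying a front or a source is called a {\sl vertex}. The strength of a vertex is the sum of the vectors $\sigma e_i$ of its incoming fronts and of the vectors $m_j$ of its sources. We start from the state $b(t)$ at $x=-\infty$ and, going from left to right, let each vertex emit the fan with its strength.

Thus interactions never create strength, and all states remain $O(\delta)$. The function $U$ depends only on $b$ and on the measure $\mm:=\sum m_j\delta_{(t_j,x_j)}$. In exchange, an event may alter all the states on its right, so $U$ is discontinuous in time. Since fronts satisfy the Rankine--Hugoniot relation,
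\be\label{residual}
\del_x\big(\del_tU+\del_xf(U)\big)=\sum_v\rr_v\,\delta_v=:\mm+\nn.
\ee
Here $\rr_v$ is the total spatial jump of $U$ leaving the vertex $v$, minus the total jump entering it. Equation \eqref{residual} defines the measure $\nn=\sum\nn_v\delta_v$.

\subsection{Elementary steps}

A {\sl chain} is a finite succession of fronts issuing from the value of the anchor. We modify chains by steps of three kinds, each with an {\sl amount} $\eps$.
\begin{itemize}
\item[(A)] Change the anchor by $[b]$; here $\eps=|[b]|$.
\item[(S)] Insert the fan of a source $m$; here $\eps=|m|$.
\item[(I)] Let two adjacent fronts with $s\ge s'$ interact as in Proposition~\ref{inter}; here $\eps=I$.
\end{itemize}
Each step ends with an {\sl update}: going from left to right, every front lying further to the right is replaced by the wave of the same family and strength issuing from the new state. By \eqref{lip}, and since the total strength is small, the left state of each such front moves by $O(\eps)$. If its strength is $\sigma_\alpha$, then its jump changes by $O(\eps|\sigma_\alpha|)$, and its speed by $O(\eps)$ in the mean.

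Let each front $\alpha$ also carry a real number $\xi_\alpha$, its {\sl shift}. We say that a step has {\sl velocity} $\zeta=(a,\beta)\in\R^2$ if two conditions hold:
\begin{itemize}
\item every front of speed $s$ that is removed or created before the update has shift $\beta-as$;
\item the update replaces a front with speed $s$ and shift $\xi$ by fronts with speeds $\widetilde s$ and shifts $\xi-a(\widetilde s-s)$.
\end{itemize}
In step (A) we take $\beta=0$.

For two fronts of the same family let $\omega_{\alpha\gamma}:=|s_\alpha-s_\gamma|$ and $\chi_{\alpha\gamma}:=1$. For two fronts of different families let $\chi_{\alpha\gamma}:=0$, and let $\omega_{\alpha\gamma}$ be $1$ if the faster one is on the left and $0$ otherwise. With sums over ordered pairs, define
$$
\begin{gathered}
Q:=\sum_{\alpha,\gamma}|\sigma_\alpha\sigma_\gamma|\,\omega_{\alpha\gamma},\qquad Z:=\sum_\alpha|\sigma_\alpha\xi_\alpha|,\\
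Y:=\sum_{\alpha,\gamma}|\sigma_\alpha\sigma_\gamma|\,\big(|\xi_\alpha|\,\omega_{\alpha\gamma}+|\xi_\alpha-\xi_\gamma|\,\chi_{\alpha\gamma}\big).
\end{gathered}
$$
The potential $Q$ is that of Glimm and Bianchini \cite{Glimm,Bi}, and $Z$ measures an infinitesimal $L^1$ distance. The last term of $Y$ is the area functional of the planar curve with edges $(\sigma_\alpha,\sigma_\alpha\xi_\alpha)$.

\begin{lemma}[Variation of the functionals]\label{steps}
Suppose that the total strength stays below $\delta$, and let $Z$ be evaluated before the step. In steps {\rm(A)} and {\rm(S)},
$$
\Delta Q\le C\delta\eps,\qquad\Delta Z\le C\eps|\zeta|,\qquad\Delta Y\le C\delta\eps|\zeta|+C\eps Z.
$$
In step {\rm(I)},
$$
\Delta Q\le-c\eps,\qquad\Delta Z\le C\eps|\zeta|,\qquad\Delta Y\le-c\eps|\zeta|+C\eps Z.
$$
\end{lemma}

\begin{proof}
An update increases $Q$, $Z$, $Y$ by at most
$$
C\delta^2\eps,\qquad C\delta\eps|a|,\qquad C\delta\eps(|\zeta|+Z),
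$$
respectively. A source inserts fronts with total strength $\eps$ and shifts $O(|\zeta|)$. This settles (A) and (S), and it remains to study an interaction before its update. Write $\xi(s):=\beta-as$. The bound on $\Delta Z$ is \eqref{test} with $q=\xi$.

Consider a front $\gamma$ that takes no part in the interaction. The pairs it forms with the interacting fronts of one family contribute to $Q$ and $Y$ terms of the form $|\sigma_\gamma|\int|q|\,d\nu$, with the same polynomials $q$ before and after. For $Q$ these are $0$, $1$, or $s-s_\gamma$. For $Y$ they are the products of these with $\xi(s)$ or $\xi_\gamma$, together with $\xi(s)-\xi_\gamma$. By \eqref{test}, all such pairs increase $Q$ by at most $C\delta I$, and $Y$ by at most $CI(\delta|\zeta|+Z)$.

We turn to the pairs of interacting fronts. If the families differ, the incoming pair contributes $2I$ to $Q$. It contributes $I(|\xi(s)|+|\xi(s')|)\ge cI|\zeta|$ to $Y$, because $s-s'\ge c$. The outgoing pairs contribute only $O(\delta I)$ and $O(\delta I|\zeta|)$.

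If the families are equal, the assertion on $Q$ is \eqref{gain}. The contribution to $Y$ is
$$
\int\phi P\,d\nu,\qquad\text{where }\ \phi(s):=|\xi(s)|+|a|,\quad P(s):=\int|s-s'|\,d\nu(s').
$$
Note that $c|\zeta|\le\phi\le C|\zeta|$. Define $\widetilde P$ in the same way from $\widetilde\nu$. The decrease of this contribution is
$$
\frac12\int\phi\,(P-\widetilde P)\,d(\nu+\widetilde\nu)+\frac12\int\phi\,(P+\widetilde P)\,d(\nu-\widetilde\nu).
$$
The second integral is at least $-C\delta I|\zeta|$. To see this, apply \eqref{test} to $\xi(s)(s-s')$ and $a(s-s')$, and integrate in $s'$. For the first integral, we have $P-\widetilde P\ge-CI$ by \eqref{test}, while
$$
\int(P-\widetilde P)\,d(\nu+\widetilde\nu)=\Acal(\nu)-\Acal(\widetilde\nu)\ge cI.
$$
The first integral is therefore at least $cI|\zeta|-C\delta I|\zeta|$. The lemma follows for small $\delta$.
\end{proof}

\begin{proposition}\label{finite}
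A $\kappa$-solution of size at most $\delta$ is defined for all times, and $\nn$ has total mass at most $C\delta^2$. The number of events has a bound that depends only on $\kappa$, the values of $b$, and the numbers of sources and of jumps of $b$.
\end{proposition}

\begin{proof}
We decompose an event into steps. First change the anchor and insert the sources. Then apply (I) as long as some vertex carries two adjacent fronts with $s\ge s'$.

For a given value of the anchor there are only finitely many chains, since strengths are multiples of $\kappa$. A step (I) with $s>s'$ strictly decreases $Q$. A step with $s=s'$ does not increase $Q$ and reduces the number of fronts. So the process stops, and by Corollary~\ref{unique} it ends with the fans prescribed by the scheme. An event involving no source and no jump of $b$ strictly decreases $Q$, which takes finitely many values. This bounds the number of events.

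Lemma~\ref{steps}, applied with all shifts equal to zero, gives
\be\label{amounts}
\sum_{\rm(A),(S)}\eps\le\delta,\qquad\sum_{\rm(I)}\eps\le C\delta^2.
\ee
The steps contribute to $\nn$ as follows:
\be\label{contrib}
\begin{array}{ll}
\text{a step (I):}&O(\eps)\ \text{ at its own vertex},\\
\text{a step (S):}&O(\delta\eps)\ \text{ at its own vertex},\\
\text{the update of a front $\alpha$:}&O(\eps|\sigma_\alpha|)\ \text{ at the vertex of $\alpha$}.
\end{array}
\ee
The bound on $\nn$ follows by summation.
\end{proof}

\section{Stability with respect to the sources}\label{s5}

\subsection{Moving the sources}

Keep the vectors $m_j$ and the successive values of $b$ fixed. Let the points $(t_j,x_j)$ and the jump times $\tau_l$ of $b$ be affine functions of $\theta\in[0,1]$, the $\tau_l$ being distinct for $0<\theta<1$. We call this a {\sl motion}. Its {\sl length} is
$$
\Lcal:=\sum_j|m_j|\,|\del_\theta(t_j,x_j)|+\sum_l|[b]_l|\,|\del_\theta\tau_l|.
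$$
Let $U^\theta$ be the corresponding $\kappa$-solution, which we assume to have size at most $\delta$.

\begin{lemma}[Continuity of the scheme]\label{cont}
Up to finitely many points, $[0,1]$ is a finite union of open intervals on each of which the states and speeds of $U^\theta$ are constant and its vertices are affine in $\theta$. Moreover, $\theta\mapsto U^\theta$ is continuous from $[0,1]$ into $L^1_{\rm loc}([0,\infty)\times\R)$.
\end{lemma}

\begin{proof}
The {\sl type} of $U^\theta$ is the chronological list of its events. It records which sources and jumps of $b$ occur at each event, and how the sources and incoming fronts are distributed among the ordered vertices. By Proposition~\ref{finite}, only finitely many types occur. The type determines all states and speeds. By induction on the events, the vertices are then affine in $\theta$. The set of $\theta$ with a given type is defined by affine equalities and inequalities, so it is an interval or a point.

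Let $\theta$ tend to an endpoint $\theta_*$ of such an interval. All vertices converge. Between two consecutive distinct limiting event times, we obtain a chain that issues from the anchor $b^{\theta_*}$ and whose fronts follow weakly ordered straight lines. Two adjacent fronts that touch inside this time interval coincide throughout it, so they have the same speed. By Proposition~\ref{inter}, they can be replaced by a single front, or by none, without changing the total strength or any other state. After these replacements the fronts are strictly ordered.

At a limiting event time, the strength located at each point changes exactly by the sources there. The fronts leaving a point have strictly increasing speeds, so they form the fan of that strength by Corollary~\ref{unique}. By induction on these times, the limit is $U^{\theta_*}$.
\end{proof}

On each interval of Lemma~\ref{cont}, let $\zeta_v:=\del_\theta(t_v,x_v)$ be the velocity of the vertex $v$. Let the shift of a front be the $\theta$-derivative of its position at a fixed time. It is constant between events.

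\begin{proposition}[Shift estimate]\label{shift}
On each of these intervals,
$$
\sup_tZ(t)\le C\Lcal,\qquad\sum_v|\nn_v|\,|\zeta_v|\le C\delta\Lcal.
$$
\end{proposition}

\begin{proof}
A front of speed $s$ that enters or leaves $v$ has shift $\del_\theta x_v-s\,\del_\theta t_v$. We assign shifts by the same formula to the fronts that appear at $v$ while an event is decomposed into steps. All vertices of one event share the same $a=\del_\theta t_v$. Hence a step (S) or (I) at $v$ has velocity $\zeta_v$, and a step (A) has velocity $(a,0)$. In particular, $\sum_{\rm(A),(S)}\eps|\zeta|=\Lcal$.

Let $\Jcal:=\sum_{\rm(I)}\eps|\zeta|$, and let $Z^*$ be the maximum of $Z$ over all the chains encountered. The functionals $Z$ and $Y$ vanish initially and are constant between events, and $Y\ge0$. Summing Lemma~\ref{steps} and using \eqref{amounts}, we find
$$
Z^*\le C(\Lcal+\Jcal),\qquad c\Jcal\le C\delta(\Lcal+Z^*).
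$$
Hence $Z^*\le C\Lcal$ and $\Jcal\le C\delta\Lcal$. The vertex of a front $\alpha$ has velocity $O(|a|+|\xi_\alpha|)$. So \eqref{contrib} yields
$$
\sum_v|\nn_v|\,|\zeta_v|\le C\Jcal+C\delta\Lcal+C\sum_{\rm steps}\eps\,(\delta|\zeta|+Z^*)\le C\delta\Lcal.\qedhere
$$
\end{proof}

\subsection{Contraction in a transport norm}

Fix $T>0$ and $X\in\R$, and set $\Omega:=\{t<T,\ x<X-\Lambda t\}$. No front can enter $\Omega$, and states are computed from the left. So the restriction of a $\kappa$-solution to $\Omega$ depends only on the sources in $\Omega$ and on the anchor in $[0,T)$. For a measure $\nu=(\nu_1,\dots,\nu_N)$ supported in $\{t\ge0\}$, put
$$
\|\nu\|_\Omega:=\sum_i\sup\Big\{\int\varphi\,d\nu_i\ :\ \operatorname{Lip}\varphi\le1,\ \varphi=0\text{ outside }\Omega\Big\}.
$$

\begin{theorem}[Contraction property]\label{contract}
Let $U,U'$ be $\kappa$-solutions with the same $\kappa$ and of size at most $\delta$. Set $\eta:=\|\mm-\mm'\|_\Omega+\|b-b'\|_{L^1(0,T)}$. Then
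\be\label{c1}
\|\nn-\nn'\|_\Omega\le C\delta\eta.
\ee
Moreover, if $t<T$ and $\psi\in C^1_c(-\infty,X-\Lambda t)$ with $|\psi|\le1$, then
\be\label{c2}
\Big|\int_0^t\!\!\int\psi_x\,\big(f(U)-f(U')\big)\,dx\,ds\Big|\le C\eta.
\ee
\end{theorem}

\begin{proof}
1. Consider first a single motion, and let $\varphi$ be $1$-Lipschitz. By Lemma~\ref{cont} and \eqref{residual}, $\nn^\theta$ is continuous in $\theta$ as a distribution. Its mass and support are bounded, so $\int\varphi\,d\nn^\theta$ is continuous. Except at finitely many $\theta$, this function is locally Lipschitz with constant $C\delta\Lcal$, by Proposition~\ref{shift}. It therefore varies by at most $C\delta\Lcal$ along the motion.

Next let $\Psi$ be a primitive of $\psi$. Integrating along each front and using $[f(U)]=s[U]$, we obtain
$$
-\int_0^t\!\!\int\psi_x\,f(U^\theta)=\sum_{\text{fronts at }t+}[U^\theta]_\alpha\,\Psi(x_\alpha(t))-\sum_{t_v\le t}\rr_v\,\Psi(x_v).
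$$
The left side is continuous in $\theta$. Except at finitely many $\theta$, the derivative of the right side is bounded by $CZ(t+)+\sum|\rr_v||\zeta_v|\le C\Lcal$. So this quantity varies by at most $C\Lcal$.

\smallskip
2. We now join $U$ to $U'$ by motions. Write $\mm=\mm'+(\mm-\mm')$, and split $\mm-\mm'$ into atoms $\pm\kappa e_i$. Apply the Kantorovich--Rubinstein duality, with the complement of $\Omega$ collapsed to a point, together with Birkhoff's theorem. The atoms in $\Omega$ can then be disposed of at total cost $\|\mm-\mm'\|_\Omega$: each is either matched with an opposite atom or sent to a nearest point outside $\Omega$. Moving them along the corresponding segments, which lie in $\{t\ge0\}$, is a motion of that length. At its end the source measure equals $\mm'$ in $\Omega$.

Then use the anchor equal to $b'$ on $[0,\tau)$ and to $b$ on $[\tau,\infty)$, and let $\tau$ increase from $0$ to $T$. This is a finite sequence of motions, of total length $\|b-b'\|_{L^1(0,T)}$. All sizes remain $O(\delta)$, and the final $\kappa$-solution coincides with $U'$ in $\Omega$. Step 1 gives \eqref{c1} and \eqref{c2}.
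\end{proof}

\section{Continuous dependence property}\label{s6}

Write $\|u\|_*:=\sup|u|+TV(u)$. An {\sl admissible solution} is a weak solution of \eqref{system} that is continuous in time with values in $L^1_{\rm loc}$, has $\|u(t)\|_*$ bounded, and satisfies Liu's condition at $\mathcal H^1$-almost every point of approximate jump. Any weak solution with $\|u(t)\|_*$ bounded is Lipschitz in time for the $L^1$ distance, and has locally bounded variation in $(t,x)$.

A {\sl front tracking approximation} is any piecewise constant function $u_h$ whose discontinuities lie on finitely many non-horizontal segments. For a discontinuity with states $u_\pm$ and speed $\lambda$, let $R$ be the Riemann solution joining $u_\pm$, and let $H$ be the step from $u_-$ to $u_+$ located at $\lambda$. Set
$$
\Ecal(u_h;t):=\int_0^t\sum_{\text{discontinuities at time }s}\|R-H\|_{L^1(\R)}\,ds.
$$
In the usual algorithms, a physical front is a piece of a Riemann solution whose speeds are within $h$ of $\lambda$, and the non-physical fronts have bounded speed and total strength at most $h$. Then $\Ecal(u_h;t)=O(ht)$.

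\begin{theorem}[$L^1$ continuous dependence for a $C^{1,1}$ flux]\label{main}
Assume \eqref{hyp}. There are $\delta_0,L>0$, depending only on $\lambda_1,\dots,\lambda_N$, with the following properties.
\begin{enumerate}
\item If $\|u_0\|_*\le\delta_0/L$, there is a global admissible solution with $u(0)=u_0$ and $\|u(t)\|_*\le L\|u_0\|_*$.
\item Any two admissible solutions with $\|u(t)\|_*,\|u'(t)\|_*\le\delta_0$ for all $t$ satisfy
\be\label{local}
\int_{x_1}^{x_2}|u'(t)-u(t)|\,dx\le L\int_{x_1-\Lambda t}^{x_2+\Lambda t}|u'(0)-u(0)|\,dx
\ee
for all $x_1<x_2$ and $t\geq0$. In particular, they satisfy \eqref{goal}.
\item Any two front tracking approximations with $\|u_h(t)\|_*,\|u_h'(t)\|_*\le\delta_0$ for all $t$ satisfy
$$
\|u_h'(t)-u_h(t)\|_{L^1}\le L\big(\|u_h'(0)-u_h(0)\|_{L^1}+\Ecal(u_h;t)+\Ecal(u_h';t)\big).
$$
If moreover $\|u_h(0)\|_*\le\delta_0/L$, then $u_h(t)$ is within $L\,\Ecal(u_h;t)$ in $L^1$ of the solution in part 1 with data $u_h(0)$.
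\end{enumerate}
\end{theorem}

If $Df$ is $M$-Lipschitz on a ball of radius $\rho$, scaling shows that the theorem holds with the same $L$ and with $\delta_0\min(\rho,1/M)$ in place of $\delta_0$. Parts 2 and 3 contain the conclusions of \cite[Theorem~6.1]{LF}, without \eqref{lefloch}. For a smooth flux and small data, part 2 identifies our solutions with those of \cite{BB}.

\begin{corollary}\label{fluid}
Consider the $p$-system, the isentropic Euler equations, or the full Euler equations, near a non-vacuum state with positive sound speed. If the pressure is a $C^{1,1}$ function of the density (and, for the full equations, of the internal energy), then the conclusions of Theorem~\ref{main} hold. No convexity is required.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{main}]
1. {\sl Limits of $\kappa$-solutions.} Let $\kappa=1/n$, and take all limits along one fixed free ultrafilter. Consider $\kappa$-solutions $U^\kappa$ of size at most $\delta$, with sources in a fixed bounded set. By \eqref{residual} and Proposition~\ref{finite}, they have locally bounded variation in $(t,x)$, uniformly in $\kappa$. They therefore converge in $L^1_{\rm loc}$. If the limit $u$ is a weak solution on $[0,T]\times\R$, we call it a {\sl limit solution}.

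A limit solution is constant for $x$ near $\pm\infty$. Writing $u_0=u(0)$, we thus have $b^\kappa\to u_0(-\infty)$ in $L^1(0,T)$. By \eqref{residual}, $\mm^\kappa+\nn^\kappa$ converges to $Du_0\otimes\delta_{t=0}$ in the sense of distributions on $\{t<T\}$. There these measures have bounded mass and support. By the Arzel\`a--Ascoli theorem, the convergence also holds in $\|\cdot\|_\Omega$.

\smallskip
2. {\sl Stability of limit solutions.} Let $u,u'$ be limit solutions with $u_0(-\infty)=u_0'(-\infty)$. By \eqref{c1},
$$
\eta\le2\,\|(\mm+\nn)-(\mm'+\nn')\|_\Omega+2\,\|b-b'\|_{L^1(0,T)}.
$$
In the limit the right side is $2\|D(u_0-u_0')\otimes\delta_{t=0}\|_\Omega$. Integrating by parts, this is at most $2\|u_0-u_0'\|_{L^1(-\infty,X)}$. By the equation, the integral in \eqref{c2} converges to $\int\psi\,\big((u-u')(t)-(u_0-u_0')\big)\,dx$. Hence
\be\label{left}
\|u(t)-u'(t)\|_{L^1(-\infty,X-\Lambda t)}\le C\,\|u_0-u_0'\|_{L^1(-\infty,X)}.
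\ee

If $U$ is a $\kappa$-solution, then $U(t,-x)$ is a $\kappa$-solution for the flux $-f$, with anchor $U(t,+\infty)$. This follows from the symmetry of Definition~\ref{wave} and the uniqueness of a fan with given right state. Its size is $O(\delta)$ by Proposition~\ref{finite}. So the mirror image of \eqref{left} holds when $u_0(+\infty)=u_0'(+\infty)$.

\smallskip
3. {\sl Existence.} Let $u_0$ be constant on each of the half-lines $x<-\rho$ and $x>\rho$, and let $\|u_0\|_*$ be small. Take $b\equiv u_0(-\infty)$ and
$$
K:=\{0\le t\le T,\ |x|\le\rho+\Lambda t\}.
$$
Choose $X$ so that $K\cap\{t<T\}\subset\Omega$. If the sources lie in $K$, so do all the vertices with $t\le T$.

Partition $K$ into small cells. Given a measure on $K$ of mass at most $1$, concentrate the mass of each cell at one of its points, and round each component toward zero to a multiple of $\kappa$. For a suitable choice of cells, this defines a rounding operator $\mathcal R$ that does not increase the mass, and whose error in $\|\cdot\|_\Omega$ is at most a number $\eps_\kappa\to0$. Define
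$$
\mm_0:=0,\qquad\mm_{k+1}:=\mathcal R\big(Du_0\otimes\delta_{t=0}-\nn_k|_{\{t\le T\}}\big),
$$
where $\nn_k$ is the measure \eqref{residual} associated with $\mm_k$. By Proposition~\ref{finite} and induction, all sizes are at most $2\|u_0\|_*$. By \eqref{c1},
$$
\|\mm_{k+1}-\mm_k\|_\Omega\le\tfrac12\|\mm_k-\mm_{k-1}\|_\Omega+2\eps_\kappa.
$$
For large $k$ we therefore have $\|\mm_k+\nn_k-Du_0\otimes\delta_{t=0}\|_\Omega\le6\eps_\kappa$. Let $U^\kappa$ be the corresponding $\kappa$-solution, and let $u$ be the limit. The distribution
$$
\del_tu+\del_xf(u)-(u_0-b)\,\delta_{t=0}
$$
is independent of $x$ on $\{t<T\}$, and it vanishes for $x$ near $-\infty$. So $u$ is a limit solution with data $u_0$, and $\|u(t)\|_*\le C\|u_0\|_*$. By \eqref{left} it is the only one, whatever $T$. We write $u(t)=S_tu_0$.

\smallskip
4. {\sl Properties of $S$.} Given two small data $u_0,u_0'$, let $w_0$ equal $u_0'$ for $x<x_1-\Lambda t$ and $u_0$ elsewhere. The mirror image of \eqref{left} gives $S_tw_0=S_tu_0$ for $x>x_1$. Applying \eqref{left} to $w_0$ and $u_0'$, we find that trajectories of $S$ satisfy \eqref{local}. By truncating the data, $S$ therefore extends to all $u_0$ with $\|u_0\|_*\le\delta_1$, for some $\delta_1>0$. We choose $\delta_0$ so that $\|u_0\|_*\le\delta_0$ implies $\|S_tu_0\|_*\le\delta_1$ for all $t$.

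A $\kappa$-solution restricted to $t\ge s$ is a $\kappa$-solution of no larger size, if its fronts at time $s$ are regarded as sources. Hence $S_{t+s}u_0=S_tS_su_0$ when $\|u_0\|_*\le\delta_0$. Similarly, $S$ commutes with translations and with the scalings $(t,x)\mapsto(\eps t,\eps x)$. Applying \eqref{local} to translates gives
\be\label{tv}
TV\big(S_tu_0;(x_1,x_2)\big)\le C\,TV\big(u_0;(x_1-\Lambda t,x_2+\Lambda t)\big).
\ee

A single fan of mesh $\kappa$ is both a $\kappa$-solution and a weak solution. By Lemma~\ref{exist}, such fans converge to any given Riemann solution. So $S$ acts on Riemann data as $R$ does.

Let $\|u_0\|_*\le\delta_0$, and let $(t,x)$ be a point of approximate jump of $u(t)=S_tu_0$. The rescalings $u(t+\eps s,x+\eps y)$ converge in $L^1_{\rm loc}$ to a single shock. They are uniformly Lipschitz in $s$, so they converge at each time. By \eqref{local}, this shock is a trajectory of $S$, hence a Riemann solution. By Lemma~\ref{liu} it satisfies Liu's condition. This proves part 1.

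\smallskip
5. {\sl Front tracking.} Let $v$ be Lipschitz in time for the $L^1$ distance, with $\|v(t)\|_*\le\delta_0$. We estimate the increments of $s\mapsto S_{t-s}v(s)$ by \eqref{local}, as in \cite[Theorem~2.9]{Br}. This gives
\be\label{error}
\|v(t)-S_tv(0)\|_{L^1(x_1,x_2)}\le C\int_0^t\limsup_{h\to0+}\frac{\|v(s+h)-S_hv(s)\|_{L^1(B)}}h\,ds,
\ee
where $B:=(x_1-\Lambda t,x_2+\Lambda t)$. On a step function, $S_h$ acts for small $h$ by juxtaposing Riemann solutions. For $v=u_h$, the integral in \eqref{error} is thus at most $\Ecal(u_h;t)$. Together with \eqref{local} for $S$, this yields part 3, once we know that the solution in part 1 is unique.

\smallskip
6. {\sl Uniqueness.} Let $u$ be admissible, with $\|u(t)\|_*\le\delta_0$. It remains to show that $u(t)=S_tu(0)$, that is, that the integrand in \eqref{error} vanishes for almost every $s$. We follow the strategy of \cite{BDL,BG}.

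Almost every time $s$ has the following two properties. First, each point $(s,y)$ is a point of approximate continuity or an admissible approximate jump of $u$. Indeed, the remaining points form an $\mathcal H^1$-null set \cite[Theorem~3.78]{AFP}. Second, $s$ is a Lebesgue point of $t\mapsto TV(u(t);J)$ for every open interval $J$ with rational endpoints. Translate such a time to $0$, and put $v(t):=S_tu(0)$ and $\nu:=|Du(0)|$.

Given $\eps>0$, choose $y_0<\dots<y_n$ such that $B\subset(y_0,y_n)$ and $\nu_k:=\nu((y_{k-1},y_k))\le\eps$. The rescalings of $u$ at $(0,y_k)$ converge, at each time, to a constant or to an admissible shock. By \eqref{local} and Lemma~\ref{liu}, those of $v$ have the same limit. Therefore
\be\label{cones}
\int_{|x-y_k|\le\Lambda h}|u(h)-v(h)|\,dx=o(h).
\ee

Let $\Delta_t:=(y_{k-1}+\Lambda t,y_k-\Lambda t)$. By \eqref{tv}, $TV(v(t);\Delta_t)\le C\nu_k$. To obtain the analogue for $u$, note that the convergence of the rescalings and lower semicontinuity give
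$$
\liminf_{t\to0+}TV\big(u(t);(y_l-\Lambda t,y_l+\Lambda t)\big)\ge\nu(\{y_l\}),\qquad l=k-1,k.
$$
Subtract these two variations from $TV(u(t);J)$, where $J\supset[y_{k-1},y_k]$ is a rational interval with $\nu(J)$ arbitrarily close to $\nu([y_{k-1},y_k])$. The Lebesgue point property gives
$$
\frac1h\int_0^h\big(TV(u(t);\Delta_t)-\nu_k\big)^+dt\longrightarrow0\qquad\text{as }h\to0+.
$$

Let $u_*$ be a value of $u(0)$ on $\Delta_0$. Let $u^\flat$ solve $\del_tu^\flat+A(u_*)\del_xu^\flat=0$ with data $u(0)$. For $w=u$ or $w=v$, Duhamel's formula and the Lipschitz continuity of $A$ give
$$
\|w(h)-u^\flat(h)\|_{L^1(\Delta_h)}\le C\int_0^h\sup_{\Delta_t}|w(t)-u_*|\;TV(w(t);\Delta_t)\,dt.
$$
Since $w(t)\to u(0)$ in $L^1$, the supremum is at most $TV(w(t);\Delta_t)+\nu_k+o(1)$. The right side is thus at most $Ch\nu_k^2+o(h)$. Summing over $k$ and using \eqref{cones}, we obtain
$$
\limsup_{h\to0+}\frac1h\|u(h)-v(h)\|_{L^1(B)}\le C\sum_k\nu_k^2\le C\eps.
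$$
As $\eps$ is arbitrary, part 2 follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fluid}]
In conservative variables each of these systems is strictly hyperbolic near the given state and has a $C^{1,1}$ flux. It can therefore be put in the form \eqref{hyp}.
\end{proof}

\section{Concluding remarks}\label{s7}

We finally show that the two hypotheses of Theorem~\ref{main} are needed. The second example is a resonance phenomenon, related to the instabilities in \cite{JMR,Je}.

\begin{proposition}[Optimality]\label{sharp}
\begin{enumerate}
\item Let $\omega$ be a concave modulus of continuity with $\omega(r)/r\to\infty$ as $r\to0$. There is a strictly hyperbolic flux on a neighborhood of $0\in\R^2$, with $|Df(u)-Df(v)|\le C\omega(|u-v|)$, for which \eqref{goal} fails for every $L$ among admissible solutions with arbitrarily small $\sup_t\|u(t)\|_*$.
\item There is an analytic strictly hyperbolic flux on $\R^3$ with the following property. For all $\eps,L>0$ there are $T>0$ and two admissible solutions on $[0,T]$, with amplitude at most $\eps$ and total variation at most $5$ at all times, that violate \eqref{goal} at $t=T$.
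\end{enumerate}
\end{proposition}

\begin{proof}
1. Put $\eps_k:=4^{-k}$ and $M_k:=\omega(\eps_k)/\eps_k\to\infty$. Let $\chi$ be smooth, supported in the unit disk, and equal to $1$ on the disk of radius $1/2$. Take $f(u_1,u_2):=(F,u_2)$, where
$$
F:=\sum_kM_k\,(u_1-2\eps_k)\,u_2\;\chi\Big(\frac{u_1-2\eps_k}{\eps_k},\frac{u_2}{\eps_k}\Big).
$$
The terms have disjoint supports. The gradient of the $k$-th term is bounded by $C\omega(\eps_k)$ and is $CM_k$-Lipschitz. By concavity, $Df$ has modulus $C\omega$. Also $Df(0)=\operatorname{diag}(0,1)$.

Near $(2\eps_k,0)$, with $z:=u_1-2\eps_k$, the system reads
$$
\del_tz+\del_x(M_ku_2z)=0,\qquad\del_tu_2+\del_xu_2=0.
$$
The shock speed is constant along each Hugoniot curve, so every shock is admissible. Let $z_0$ be a step function supported in $(0,1)$, with $|z_0|\le\eps_k/4$ and $TV(z_0)=M_k^{-1/2}$. One solution is $(z,u_2)=(z_0,0)$. The other has the same $z$ at $t=0$, and $u_2=\beta\mathbf 1_{(t-1,t)}(x)$ with $\beta>0$ small.

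Inside the pulse, $z$ is multiplied by $(1-M_k\beta)^{-1}$ and travels with speed $M_k\beta$. Once the pulse has passed, $z_0$ has been translated by $M_k\beta/(1-M_k\beta)$. For small $\beta$, the $L^1$ distance thus grows from $\beta$ at $t=0$ to at least $M_k^{1/2}\beta$ at $t=3$. Both solutions satisfy $\|u(t)\|_*\le C(\eps_k+M_k^{-1/2})$. Let $k\to\infty$.

\smallskip
2. For $w\in\R$ let $e_+:=(\cos w,\sin w)$ and $e_-:=(-\sin w,\cos w)$. Let $B(w)$ be the matrix with $Be_\pm=\pm e_\pm$. Consider
$$
\del_tw=0,\qquad\del_tz+\del_x\big(B(w)z\big)=0,\qquad z\in\R^2.
$$
The characteristic and shock speeds are $-1,0,1$, so every shock is admissible. Write $B(w)z=\alpha e_++\beta e_-$. Where $w$ is constant, $\alpha$ moves to the right and $\beta$ to the left. Across a jump $\phi$ of $w$, the vector $B(w)z$ is continuous. The outgoing values are therefore
$$
\alpha_+=\sec\phi\;\alpha_-+\tan\phi\;\beta_+,\qquad\beta_-=\sec\phi\;\beta_++\tan\phi\;\alpha_-.
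$$
Let $w$ vanish for $x<1$ and jump by $2(-1)^j/n$ at $x=j$, for $j=1,\dots,2n$. Then $TV(w)=4$ and $|w|\le2/n$. We compare the solution $z=0$ with the solution whose data are $\alpha=\eta\mathbf 1_{(0,1)}$ and $\beta=0$.

The latter is a sum of pulses of unit width, one for each sequence of transmissions and reflections. By induction, at the integer time $k$ every right-moving pulse in $(j,j+1)$ has sign $(-1)^{(k-j)/2}$, and every left-moving one has sign $(-1)^{(k+j+1)/2}$. So pulses never cancel. Transmission never decreases their mass, since $\sec\phi\ge1$.

A pulse crossing the cell $(n,n+1)$ then meets $n$ jumps of $w$. Its reflections at these jumps send back through this cell at least $n\tan(2/n)\ge2$ times its mass. Iterating, we see that $\|z(k)\|_{L^1}/\|z(0)\|_{L^1}\to\infty$ as $k\to\infty$. We choose $n$ large, then $T$ large, and finally $\eta$ so small that the amplitude and total variation of $z$ are negligible on $[0,T]$.
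\end{proof}

Thus Theorem~\ref{main} has no extension to arbitrary total variation for general systems of three equations. We do not know whether \eqref{goal} holds for $N=2$, and in particular for the $p$-system with a general pressure, with a constant depending only on the range of the solutions and on a large bound for their total variation. For genuinely nonlinear or linearly degenerate fields, stability near large wave patterns is studied in \cite{Le}. Our argument does not reach this case, since it needs the factor $C\delta$ in \eqref{c1} to be less than $1$.

\end{document}
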